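\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,centering]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{oss}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\AD}{\mathcal{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Du}{\mathcal{I}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[The sharp threshold for non-uniqueness]{The sharp threshold for non-uniqueness of finite energy weak solutions of hyperdissipative Navier-Stokes systems}
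\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q30; secondary 35A02, 76D03, 76D05}
\keywords{Navier-Stokes equations, convex integration, non-uniqueness, logarithmic hyper-dissipation}

\begin{abstract}
We consider the Navier-Stokes equations on the torus of dimension $d\ge2$, with a dissipation whose symbol $m$ is, up to constants, a non-decreasing function of $|k|$. No smoothness of $m$ is assumed. We prove that weak solutions in $C_tL^2_x$ are unique if and only if $\sum_k|k|^2(1+m(k))^{-2}<\infty$. When the series diverges, every datum of finite energy has infinitely many solutions. For the three dimensional symbol $|k|^{5/2}\log^{-\beta}(10+|k|_1)$, where Romito and Triggiano obtained non-uniqueness for $\beta>\frac{29}2$, the exact range is $\beta\ge-\frac12$. The proof is a convex integration scheme whose building blocks are nested jets, which share the cancellation of one stress among many scales.
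\end{abstract}
\maketitle

\section{Introduction}

This paper is about weak solutions with zero spatial mean of the system
\begin{equation}\label{MainEq}
\begin{cases}
\partial_tu+\Div(u\otimes u)+Du+\nabla p=0,\\
\Div(u)=0,
\end{cases}
\end{equation}
on the torus $\T^d$, $d\ge2$. The dissipation is given by $\widehat{Du}(k)=m(k)\hat u(k)$, where the \emph{symbol} $m:\Z^d\to[0,\infty)$ is even and $m(0)=0$. The main example is
\begin{equation}\label{LogSymbol}
m(k)=\nu\,\frac{|k|^{2\theta}}{\log^\beta(10+|k|_1)},\qquad \nu,\theta>0,\quad\beta\in\R.
\end{equation}
A positive $\beta$ weakens the dissipation and a negative $\beta$ strengthens it.

For $\beta=0$ and $\theta\ge\frac{d+2}4$, smooth data generate global smooth solutions, by a theorem of Lions \cite{L69}. Tao \cite{T09} and Barbato, Morandin and Romito \cite{BMR14} extended this to slightly weaker dissipations. For symbols $|k|^{(d+2)/2}/g(|k|)$ the condition in \cite{BMR14} is $\int^\infty\frac{ds}{sg(s)}=\infty$, which corresponds to $\beta\le1$.

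Uniqueness in $C_tL^2_x$, with no energy inequality, is a different question. For $d=3$ it was disproved by Buckmaster and Vicol \cite{BV19} when $\theta=1$, and by Luo and Titi \cite{LT20} and Buckmaster, Colombo and Vicol \cite{BCV22} when $\theta<\frac54$. Romito and Triggiano \cite{RT24} reached $\theta=\frac54$ under the condition $\beta>\frac{29}2$, and asked whether $\beta$ can be brought closer to the regularity threshold.

At and above the Lions exponent, uniqueness is known to fail in spaces larger than $C_tL^2_x$, see \cite{LQZZ22,CL23,CH26}. Cheskidov and Hou \cite{CH26} also show that it holds in $C_tL^2_x$ when $\theta>\frac{d+2}4$. Very recently Hou \cite{H26} proved non-uniqueness in $C_tL^2_x$ in the critical case $d=2$, $D=-\Delta$, by what is there called a skipping-stone mechanism. That statement is a special case of ours, and we claim no novelty for it. We did not have access to the full text of \cite{H26}, and cannot say how close the two mechanisms are.

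We determine the exact threshold, in every dimension. For symbols that are non-decreasing in $|k|$ up to constants, uniqueness holds in $C_tL^2_x$ if and only if the series
\begin{equation}\label{Sigma}
\Sigma(m)=\sum_{k\in\Z^d}\frac{|k|^2}{(1+m(k))^2}
\end{equation}
converges. For \eqref{LogSymbol} with $\theta=\frac{d+2}4$, uniqueness fails exactly when $\beta\ge-\frac12$. So it fails throughout the logarithmic range of \cite{T09,BMR14}, and even for some dissipations strictly stronger than that of Lions. The theorem of \cite{RT24} also contains an approximation estimate in a norm adapted to $D$. We show that this estimate holds exactly when $\beta>0$.

A jet of frequency $N$ which moves fast enough to be insensitive to $D$ can convert a stress of mass $S$ into kinetic energy of order $b(N)^2S^2$, where $b(N)\approx N^{1+d/2}/m(N)$. If $b$ is unbounded, one jet can convert all of the stress. If $b$ is bounded, we hand the remaining stress to a smaller and faster jet, which sweeps the first one, and we repeat. The masses obey $S_{j+1}=S_j-c_j^2S_j^2$ with $c_j\approx b(N_j)$, so they tend to zero exactly when $\sum_jb(N_j)^2=\infty$.

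Several ingredients come from earlier work. The iteration follows \cite{BV19,LT20,RT24}, and travelling jets were introduced in \cite{BCV22}. Reproducing a stress as the time average of a moving concentrated object is an idea of Bru\`e, Colombo and Kumar \cite{BCK24}, adapted to the Navier-Stokes equations in \cite{NW26}. The slow decay of $S_j$ is analogous to the logarithmic factor in the singular solutions of the doubly critical heat equation \cite{NS85,Te02}. The use of non-negative stresses and prescribed energies follows \cite{DS10,SW12}. Finally, we absorb the dissipation in a correction of the velocity, given by a Duhamel integral and small in $L^2$; this is why $m$ needs no smoothness. A similar integral is used for the planar Laplacian in \cite{ZZ26}.

Section~\ref{s:main} contains the statements and reduces the main theorem to an iteration lemma. Section~\ref{s:fourier} collects estimates on multipliers. The iteration lemma is proved in Section~\ref{s:iter}, and the approximation estimate in Section~\ref{s:approx}.

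\subsection{Notations}
We give $\T^d=\R^d/(2\pi\Z)^d$ the Lebesgue measure of total mass one, and write $\|\cdot\|_p$ for the norm of $L^p(\T^d)$. Matrices carry the Frobenius norm, and $R\ge0$ means that $R$ is positive semidefinite. The space $H$ consists of the real divergence-free fields in $L^2$ with zero mean, and $P_H$ is the orthogonal projection onto it. The spectrum of a function is the support of its Fourier transform. Dyadic numbers are $1,2,4,\dots$, and $|k|_1=\sum_i|k_i|$. We set
\[
\gamma=1+\tfrac d2,\qquad \langle k\rangle=\max(1,|k|),\qquad \omega(s)=\max(s,1/s)^{1/4}\quad(s>0).
\]
Note that $\omega(ss')\le\omega(s)\omega(s')$.

\section{Main result}\label{s:main}

\begin{defn}
A weakly continuous map $v$ from an interval $I$ to $H$ is a \emph{weak solution} of \eqref{MainEq} if each Fourier coefficient of $\partial_tv+Dv+P_H\Div(v\otimes v)$ vanishes as a distribution in the interior of $I$.
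\end{defn}

When $m$ grows at most polynomially, this is the usual formulation with smooth divergence-free test fields. All equations containing $D$ are understood mode by mode.

\begin{defn}
A symbol is \emph{quasi-monotone} if there is $C_0\ge1$ such that
\[
1+m(k)\le C_0\,(1+m(k'))\qquad\text{whenever }|k'|\ge C_0|k|.
\]
\end{defn}

This holds whenever $1+m$ is comparable to a non-decreasing function of $|k|$. In particular it holds for \eqref{LogSymbol}.

\begin{thm}\label{MainThm}
Let $d\ge2$ and let $m$ be a symbol.
\begin{enumerate}
\item If $\Sigma(m)<\infty$, then each $u_0\in H$ is the initial value of exactly one weak solution on $[0,\infty)$, and this solution is in $C([0,\infty),H)$.
\item If $\Sigma(m)=\infty$ and $m$ is quasi-monotone, then the following hold.
\begin{enumerate}
\item[(a)] Let $u_0\in H$, and let $e\in C([0,\infty))$ satisfy $e(0)=\|u_0\|_2^2<e(t)$ for all $t>0$. There is a weak solution $v\in C([0,\infty),H)$ with $v(0)=u_0$ and $\|v(t)\|_2^2=e(t)$. In particular, every datum has infinitely many solutions.
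\item[(b)] Let $I$ be a bounded open interval, $u\in C_c(I,H)$, $1\le p<2$ and $\epsilon>0$. There is a weak solution $v\in C(\R,H)$, vanishing outside $I$, with $\sup_t\|v(t)-u(t)\|_p\le\epsilon$.
\end{enumerate}
\end{enumerate}
\end{thm}

For the symbol \eqref{LogSymbol}, the series \eqref{Sigma} converges together with the integral $\int^\infty s^{d+1-4\theta}\log^{2\beta}(s)\,ds$. This gives the following.

\begin{cor}
For the symbol \eqref{LogSymbol}, weak solutions are unique in $C_tL^2_x$ if $\theta>\frac{d+2}4$, or if $\theta=\frac{d+2}4$ and $\beta<-\frac12$. In all other cases, every $u_0\in H$ has infinitely many weak solutions in $C([0,\infty),H)$.
\end{cor}

In the same way, for a positive non-decreasing radial symbol $|k|^\gamma/g(|k|)$, uniqueness fails if and only if $\int^\infty g(s)^2\frac{ds}s=\infty$.

The next result gives the exact range of the approximation estimate in \cite{RT24}. As there, $T_M$ denotes the multiplier with symbol $\log^{-\beta}(10+|k|_1)$, acting on functions with zero mean.

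\begin{thm}\label{ApproxThm}
Let $d=3$ and let $m$ be given by \eqref{LogSymbol} with $\theta=\frac54$. Let $u\ne0$ be a smooth divergence-free field on $\R\times\T^3$, with zero mean and compact support in time. The following are equivalent:
\begin{enumerate}
\item for every $\epsilon>0$ there is a weak solution $v\in C(\R,H)$, with compact support in time, such that $\sup_t\||\nabla|^{3/2}T_M(v-u)(t)\|_1\le\epsilon$;
\item $\beta>0$.
\end{enumerate}
\end{thm}

A \emph{subsolution} on an open interval $I$ is a pair $(v,R)$, with $v\in C(I,H)$ and $R\in C(I,L^1)$ symmetric, such that
\begin{equation}\label{ApproxEq}
\partial_tv+Dv+P_H\Div(v\otimes v+R)=0,\qquad R\ge0.
\end{equation}
Its energy is $\En(v,R)=\|v\|_2^2+\int\Tr R\,dx$, a continuous function of time. Adding a scalar multiple of $\Id$ to $R$ does not affect the equation, and $R+|R|\Id\ge0$ for every symmetric $R$.

\begin{lemma}[Iteration Lemma]\label{IterLemma}
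Let $m$ be quasi-monotone with $\Sigma(m)=\infty$. Let $(v_q,R_q)$ be a subsolution on $I$, and let $\delta:I\to(0,\infty)$ be continuous. There is a subsolution $(v_{q+1},R_{q+1})$ on $I$ such that, at every time,
\begin{align*}
\int\Tr R_{q+1}\,dx&\le\delta,& |\En(v_{q+1},R_{q+1})-\En(v_q,R_q)|&\le\delta,\\
\|v_{q+1}-v_q\|_1&\le\delta,& \|v_{q+1}-v_q\|_2^2&\le\int\Tr R_q\,dx+\delta.
\end{align*}
\end{lemma}

\begin{oss}[On quasi-monotonicity]
The hypothesis cannot simply be dropped. Let $m(k)=0$ on $\Z e_1$ and $m(k)=|k|^{d+4}$ elsewhere, so that $\Sigma(m)=\infty$. Write $v=v^\flat+v^\sharp$, where $v^\flat$ collects the modes in $\Z e_1$. Since $v^\flat$ is a shear flow,
\[
\partial_tv^\flat=-P_H\Div(v^\sharp\otimes v^\sharp)^\flat.
\]
Let $w$ be the difference of two solutions with the same datum, and set $\|v\|_W=\sum|k||\hat v(k)|$. Duhamel's formula gives, as $t\to0$,
\[
\|v^\sharp(t)\|_W\le Ct^{-\frac{d+1}{d+4}},\qquad \|w^\sharp(t)\|_W\le o(1)\sup_{s\le t}\|w(s)\|_2.
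\]
The equation for $v^\flat$ then gives $\|w^\flat(t)\|_2\le o(1)\sup_{s\le t}\|w(s)\|_2$, and uniqueness follows.

On the other hand, no structure is needed if $\liminf_{r\to\infty}r^{-\gamma}\max_{|k|\le r}m(k)=0$. By the last sentence of Proposition~\ref{Block}, the proof of Theorem~\ref{MainThm}(2) applies to all such symbols. We do not know whether it is enough, in general, that $m$ be bounded above by a quasi-monotone symbol with divergent series.
\end{oss}

\begin{oss}
Our results concern the class $C_tL^2_x$. They say nothing about uniqueness of Leray-Hopf solutions.
\end{oss}

We now deduce Theorem~\ref{MainThm} from the Iteration Lemma, through the following statement.

\begin{prop}\label{hPrinciple}
Let $m$ be quasi-monotone with $\Sigma(m)=\infty$, and let $(u,R)$ be a subsolution on $I$. Let $e$ and $\epsilon$ be continuous functions on $I$, with $e>\En(u,R)$ and $\epsilon>0$. There is a weak solution $v\in C(I,H)$ with $\|v(t)\|_2^2=e(t)$ and $\|v(t)-u(t)\|_1\le\epsilon(t)$ for all $t\in I$.
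\end{prop}

\begin{proof}
Put $\Gamma=e-\En(u,R)$ and $(v_0,R_0)=(u,R)$. Suppose that $\En(v_q,R_q)=e-2^{-q}\Gamma$, and apply Lemma~\ref{IterLemma} with $\delta=2^{-q-1}\min(\epsilon,\Gamma)$. The new energy lies between $e-\frac32\,2^{-q}\Gamma$ and $e-2^{-q-1}\Gamma$. We raise it to the second value by adding to $R_{q+1}$ a non-negative, time dependent multiple of $\Id$. After this, $\int\Tr R_{q+1}\,dx\le2^{1-q}\Gamma$.

Hence $R_q\to0$ in $L^1$ and $\sum_q\|v_{q+1}-v_q\|_2$ converges, both locally uniformly in time. The limit of $v_q$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
Let $v_N$ be the Galerkin approximation with datum $u_0$, on the modes with $\max_i|k_i|\le N$. Then $\|v_N(t)\|_2\le\|u_0\|_2$, and each Fourier coefficient is Lipschitz in time uniformly in $N$. Along a subsequence, $v_N$ converges in $H^{-1}$, locally uniformly in time, to some $\bar v$ with $\bar v(0)=u_0$.

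\emph{Proof of (1).} We use $|\widehat{v\otimes v'}(k)|\le\|v\|_2\|v'\|_2$ and
\[
\int_0^te^{-m(k)s}\,ds\le\min\Bigl(t,\frac1{m(k)}\Bigr)\le\frac{1+t}{1+m(k)}.
\]
By Duhamel's formula,
\[
|\hat v_N(t,k)|\le|\hat u_0(k)|+\|u_0\|_2^2\,\frac{(1+t)|k|}{1+m(k)}.
\]
The right side is square summable. So the convergence takes place in $L^2$, and $\bar v\in C([0,\infty),H)$ is a weak solution.

If two weak solutions have the same datum and are bounded by $\Lambda$ on a compact time interval, their difference $w$ satisfies
\[
\|w(t)\|_2\le2\Lambda\Bigl(\sum_{k\ne0}|k|^2\min\bigl(t,m(k)^{-1}\bigr)^2\Bigr)^{1/2}\sup_{s\le t}\|w(s)\|_2.
\]
The sum tends to zero with $t$, by dominated convergence. So $w$ vanishes for a time depending only on $\Lambda$ and $m$, and we can repeat the argument.

\emph{Proof of (2a).} Let $u_N$ and $F_N$ be the convolutions of $v_N$ and $v_N\otimes v_N$ with the product Fej\'er kernel of degree $N$. This kernel is a probability density, so
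\[
\partial_tu_N+Du_N+P_H\Div F_N=0,\qquad F_N\ge u_N\otimes u_N,\qquad\int\Tr F_N\,dx\le\|u_0\|_2^2.
\]
Also $u_N\to\bar v$ in the same sense as $v_N$. Take a smooth, locally finite partition of unity $(\psi_i)$ on $(0,\infty)$ with compact supports, and indices $N_i$ in the subsequence. With the anti-divergence $\AD$ of Lemma~\ref{AntiDiv}, set
\begin{gather*}
u=\sum_i\psi_iu_{N_i},\qquad E=-\AD\sum_i\psi_i'\,(u_{N_i}-\bar v),\\
R=\sum_i\psi_iF_{N_i}-u\otimes u+E+|E|\Id.
\end{gather*}
Since $\sum\psi_i'=0$, the equation in \eqref{ApproxEq} holds, and $R\ge0$ by convexity. Moreover $\En(u,R)\le\|u_0\|_2^2+2d\|E\|_1$.

If the $N_i$ are large enough, then $\En(u,R)<e$ and $\|u(t)-\bar v(t)\|_{H^{-1}}\le t$ on $(0,\infty)$. Apply Proposition~\ref{hPrinciple} with $\epsilon(t)=t$. As $t\to0$, the solution $v(t)$ tends to $u_0$ in distributions, and $\|v(t)\|_2\to\|u_0\|_2$. So $v(t)\to u_0$ in $H$.

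\emph{Proof of (2b).} By density we may assume that $u$ is smooth in time and a trigonometric polynomial in space. Let
\[
R'=-u\otimes u-\AD(\partial_tu+Du),\qquad R=R'+|R'|\Id.
\]
Then $(u,R)$ is a subsolution with compact support in $I$. Choose a continuous $e>\En(u,R)$ which tends to zero at the endpoints of $I$. The solution given by Proposition~\ref{hPrinciple}, extended by zero, is in $C(\R,H)$, and is therefore a weak solution on $\R$. The bound on $\|v-u\|_2$ depends only on $e$, while $\|v-u\|_1$ is as small as we wish. The claim follows by interpolation.
\end{proof}

\section{Preliminaries on Fourier multipliers}\label{s:fourier}

Let $\Delta_i$, $i\ge0$, be Littlewood-Paley projections with symbols $\psi(2^{-i}k)$. Here $\psi\ge0$ is smooth, radial and supported in $\frac12\le|k|\le2$, and the symbols add up to $1$ for $|k|\ge1$. If $T_a$ is a multiplier whose symbol $a$ is smooth away from the origin and homogeneous of degree $s$, we have the standard bound
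\begin{equation}\label{LP}
\|T_a\Delta_ig\|_1\le C_a2^{is}\|\Delta_ig\|_1.
\end{equation}
We use a variant of the anti-divergence of \cite{DS13}, without the condition on the trace.

\begin{lemma}\label{AntiDiv}
For a vector field $u$ with zero mean, define the symmetric tensor $\AD u$, with zero mean, by
\[
\widehat{\AD u}(k)=-\frac i{|k|^2}\Bigl(k\otimes\hat u(k)+\hat u(k)\otimes k-\frac{k\cdot\hat u(k)}{|k|^2}\,k\otimes k\Bigr).
\]
Then $\Div\AD u=u$ and $\|\AD u\|_2\le C\|u\|_{H^{-1}}$. If the spectrum of $u$ lies in $|k|\ge\sigma\ge1$, then $\|\AD u\|_1\le C\sigma^{-1}\|u\|_1$.
\end{lemma}

\begin{proof}
The first two claims are read off the symbol. For the third, sum \eqref{LP} with $s=-1$ over $2^i\ge\sigma/2$.
\end{proof}

The building blocks will depend on the symbol only through a monotone majorant.

\begin{defn}
A non-decreasing function $\mu:[0,\infty)\to(0,\infty)$ is \emph{admissible} if
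\[
\sum_{N\text{ dyadic}}b(N)^2=\infty,\qquad\text{where } b(N)=\frac{N^\gamma}{\mu(N)}.
\]
For $\kappa\in(0,1]$, we denote by $\mathcal N(\mu,\kappa)$ the set of all functions $n:\Z^d\setminus\{0\}\to(0,\infty)$ with
\[
\kappa\,\mu(\kappa|k|)\le n(k)\le\mu(|k|).
\]
\end{defn}

By monotonicity, $r\mapsto c\mu(c'r)$ is admissible whenever $\mu$ is, for all $c,c'>0$.

\begin{lemma}\label{Majorant}
Let $m$ be quasi-monotone with $\Sigma(m)=\infty$, and set $\mu(r)=1+\max_{|k|\le r}m(k)$. Then $1+m\in\mathcal N(\mu,1/C_0)$, and $\mu$ is admissible.
\end{lemma}

\begin{proof}
The first claim restates quasi-monotonicity. It gives
\[
\Sigma(m)\le C_0^2\sum_k\frac{|k|^2}{\mu(|k|/C_0)^2}\le C+C\sum_Nb(N)^2,
\]
by grouping the frequencies in dyadic shells.
\end{proof}

The function $b$ may be very irregular. The next lemma selects scales at which it is almost maximal.

\begin{lemma}\label{Regular}
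Let $\mu$ be admissible with $b$ bounded. Given $N_0$ and a dyadic $B\ge2$, there are dyadic numbers $N_j\ge N_0$, $j\ge1$, such that $N_{j+1}\ge BN_j$, $\sum_jb(N_j)^2=\infty$, and
\begin{equation}\label{RegularScale}
\mu(N)\ge\mu(N_j)\,\frac{(N/N_j)^\gamma}{\omega(N/N_j)}\qquad\text{for all dyadic }N.
\end{equation}
Moreover there is $c=c(d,\mu,\kappa)>0$ such that every $n\in\mathcal N(\mu,\kappa)$ satisfies
\begin{equation}\label{LowerBound}
n(k)\ge c\,\underline n_j(k),\qquad\text{where }\ \underline n_j(k)=\mu(N_j)\,\frac{(|k|/N_j)^\gamma}{\omega(|k|/N_j)}.
\end{equation}
\end{lemma}

\begin{proof}
Call a dyadic $N'$ regular if $b(N)\le b(N')\omega(N/N')$ for all dyadic $N$. This is \eqref{RegularScale} with $N'$ in place of $N_j$.

For each $N$, let $N^*$ maximize $N'\mapsto b(N')/\omega(N'/N)$. The maximum exists because $b$ is bounded. Since $\omega$ is submultiplicative, $N^*$ is regular. Also $b(N)\le b(N^*)/\omega(N^*/N)$, so
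\[
\sum_Nb(N)^2\le\sum_{N'\text{ regular}}b(N')^2\sum_N\omega(N'/N)^{-2}\le C\sum_{N'\text{ regular}}b(N')^2.
\]
The last sum therefore diverges. It still diverges when restricted to $N'\ge N_0$ and to a suitable residue class of $\log_2N'$ modulo $\log_2B$. This defines $(N_j)$.

For \eqref{LowerBound}, take the dyadic $N$ with $N\le\max(1,\kappa|k|)<2N$. Then $\kappa|k|/2\le N\le|k|$ and $\mu(\kappa|k|)\ge\mu(N)\mu(0)/\mu(1)$, and we apply \eqref{RegularScale}.
\end{proof}

We next locate the Fourier transform of a long thin box.

\begin{lemma}\label{Box}
Let $K\ge2$, $0<r\le K^{-2}$ and $\ell=Kr$. Set
\[
\Omega=[0,\ell)\times[0,r)^{d-1},\qquad\phi=|\Omega|^{-1}\mathbf 1_\Omega,\qquad\pp(k)=|\Omega|\,|\hat\phi(k)|^2.
\]
Define $\varepsilon(k)=K^{-1/2}$ if
\begin{equation}\label{GoodSet}
\ell|k_1|\ge K^{-1},\qquad r|k|\le K,\qquad|k_1|\le K^{-1/2}|k|,
\end{equation}
and $\varepsilon(k)=1$ otherwise. Then $|\hat\phi|\le1$, $|k_1\hat\phi(k)|\le2/\ell$, and, with $C=C(d)$,
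\[
\sum_k\omega(r\langle k\rangle)\,\pp(k)\le C,\qquad\sum_k\omega(r\langle k\rangle)\,\varepsilon(k)^2\,\pp(k)\le CK^{-1/8}.
\]
\end{lemma}

\begin{proof}
Let $s_i$ be the sides of $\Omega$. Then $|\hat\phi(k)|=\prod_i|\sin(k_is_i/2)/(k_is_i/2)|$, which gives the first two bounds. By Plancherel's identity, $\pp$ is a product probability measure on $\Z^d$, and its marginals are at most $Cs_i\min(1,|k_is_i|^{-2})$. Thus, for $y>0$,
\[
\pp\{s_i|k_i|\ge y\}\le C/y,\qquad\pp\{s_i|k_i|\le y\}\le C(y+s_i).
\]
Since $r=s_2\le s_i$, it follows that $\pp\{r\langle k\rangle\ge y\}\le C/y$ and $\pp\{r\langle k\rangle\le y\}\le Cy$. In the second inequality we use that the set is empty for $y<r$. Hence $\sum\omega(r\langle k\rangle)^2\pp(k)\le C$.

The first two conditions in \eqref{GoodSet} fail with probability at most $C/K$. If the third fails, then $\ell|k_1|\ge K^{1/4}$ or $r|k_2|\le K^{-1/4}$, which has probability at most $CK^{-1/4}$. The Cauchy-Schwarz inequality now gives both estimates.
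\end{proof}

If $r_{j+1}\le r_j/2$ and $\omega_j(k)=\omega(r_j\langle k\rangle)$, then $\sum_j\omega_j(k)^{-1}\le C$. Consequently, for any functions $y_j$ on $\Z^d$,
\begin{equation}\label{Orth}
\sum_k\Bigl|\sum_jy_j(k)\Bigr|^2\le C\sum_j\sum_k\omega_j(k)\,|y_j(k)|^2.
\end{equation}

The last two lemmas are needed only for Theorem~\ref{ApproxThm}.

\begin{lemma}\label{LogKernel}
If $\beta>0$, then $T_M$ is the convolution with a function $\mathcal K\in L^1(\T^d)$. In particular $\|\Delta_i\mathcal K\|_1\to0$ as $i\to\infty$.
\end{lemma}

\begin{proof}
The function $s\mapsto\log^{-\beta}(10+s)$ is completely monotone, being the composition of $y^{-\beta}$ with a Bernstein function. By Bernstein's theorem it equals $\int e^{-sy}\,d\vartheta(y)$ for a finite positive measure $\vartheta$ on $[0,\infty)$; see \cite{SSV12} for both facts. It vanishes at infinity, so $\vartheta(\{0\})=0$.

For $y>0$, the numbers $e^{-y|k|_1}$ are the Fourier coefficients of a product of Poisson kernels, which is a probability density. Integrating these densities against $\vartheta$ gives $\mathcal K$. The last claim holds for every $L^1$ function, by density of trigonometric polynomials.
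\end{proof}

The following is a periodic form of an inequality of Bourgain and Brezis \cite{BB07} and Maz'ya \cite{M10}. The argument is Maz'ya's.

\begin{lemma}\label{Mazya}
If $d=3$ and $w\in H$, then $\|w\|_2\le C\||\nabla|^{3/2}w\|_1$.
\end{lemma}

\begin{proof}
Let $u=|\nabla|^{3/2}w$ and $a(k)=|k|^{-3}(\Id-3|k|^{-2}k\otimes k)$. Since $k\cdot\hat u(k)=0$,
\[
\|w\|_2^2=\sum_{i\ge0}\sum_k\overline{\hat u(k)}\cdot\psi(2^{-i}k)\,a(k)\,\hat u(k).
\]
By Poisson summation, the kernel of $\psi(2^{-i}k)a(k)$ is $\sum_{l\in\Z^3}\Theta(2^i(x+2\pi l))$, for a fixed Schwartz function $\Theta$. We have $\Theta(0)=0$, because $a$ has zero average on spheres. So $|\Theta(y)|\le C\min(|y|,|y|^{-4})$, and the absolute values of these kernels have a bounded sum. This gives $\|w\|_2^2\le C\|u\|_1^2$.
\end{proof}

\section{Proof of the Iteration Lemma}\label{s:iter}

We first construct a scalar building block. We then use it to cancel a stress of the form $h\chi\,\xi\otimes\xi$, with $\chi$ close to an indicator function. A general stress is a sum of such layers, up to a small error.

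\subsection{Nested jets}
The block is an approximate solution of $\partial_tf+T_nf+\partial_1(f^2)=0$, simultaneously for all $n\in\mathcal N(\mu,\kappa)$, and most of its frequencies are almost orthogonal to $e_1$.

\begin{prop}\label{Block}
Let $\mu$ be admissible and let $\kappa,\eta\in(0,1]$. There are bounded measurable functions $f,\rho:\R\times\T^d\to[0,\infty)$ such that, at every time,
\begin{gather}
\int\rho\,dx=1,\qquad\|\rho-f^2\|_1\le\eta,\qquad\|f\|_1\le\eta,\label{B1}\\
\sum_{k\ne0}\frac{k_1^2}{|k|^2}\,|\hat f(k)|^2\le\eta^2.\label{B2}
\end{gather}
Moreover, for $n\in\mathcal N(\mu,\kappa)$, define the function $g_n$ with zero mean by
\[
\hat g_n(t,k)=-ik_1\int_{-\infty}^te^{-n(k)(t-s)}\hat\rho(s,k)\,ds,
\]
so that $(\partial_t+T_n)g_n=-\partial_1\rho$. Then $g_n\in C(\R,L^2)$ and
\begin{equation}\label{B3}
\sup_t\|g_n(t)-f(t)\|_2\le\eta.
\end{equation}
If $b$ is unbounded, this holds for every $n$ with $0<n(k)\le\mu(|k|)$.
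\end{prop}

\begin{proof}
In this proof $C$ depends only on $d$, $\mu$ and $\kappa$.

\emph{Step 1: the parameters.} There will be $J$ levels, each made of $L$ boxes. Given a large $K$ and frequencies $N_j\ge K^3$, set
\[
r_j=\frac K{N_j},\qquad\ell_j=\frac{K^2}{N_j},\qquad W_j=K^4\,\frac{\mu(N_j)}{N_j}.
\]
Let $\Omega_j,\phi_j,\pp_j,\varepsilon_j$ be the objects of Lemma~\ref{Box} for $r=r_j$, and let $\omega_j(k)=\omega(r_j\langle k\rangle)$. The boxes of level $j$ will move with speed $V_j\ge W_j$. We define
\begin{equation}\label{Masses}
c_j=\frac1{V_j|\Omega_j|^{1/2}},\qquad S_1=\frac1L,\qquad a_j=c_jS_j,\qquad S_{j+1}=S_j-a_j^2.
\end{equation}
Note that
\begin{equation}\label{Efficiency}
W_j^{-1}|\Omega_j|^{-1/2}=(2\pi)^{d/2}K^{-(d+9)/2}\,b(N_j).
\end{equation}

\emph{First case: $b$ is unbounded.} Take $J=L=1$, and choose a dyadic $N_1\ge K^3$ for which \eqref{Efficiency} is at least $1$. Then $V_1=|\Omega_1|^{-1/2}$ satisfies $V_1\ge W_1$, and $S_2=0$.

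\emph{Second case: $b$ is bounded.} We take, in this order, an integer $L\ge2$, a number $K\ge2L+2$, a power $Q\ge K^3$ of $L+1$, and a dyadic $B\ge Q^{8d}$. Let $(N_j)$ be given by Lemma~\ref{Regular}, with $N_0=K^3$. Since $\gamma\ge2$, \eqref{RegularScale} gives $W_j\ge B^{3/4}W_{j-1}$.

For $j\ge2$, let $\tau_j$ be the largest number in $(L+1)^{\Z}$ with $\ell_{j-1}/\tau_j\ge W_j$. Set
\[
U_j=\frac{\ell_{j-1}}{\tau_j},\qquad V_1=W_1,\qquad V_j=V_{j-1}+U_j,\qquad\bar\tau_j=Q^{d-1}\tau_j.
\]
Then $W_j\le U_j\le(L+1)W_j$, and so $W_j\le V_j\le(2L+2)W_j$. Moreover
\begin{equation}\label{Separation}
\ell_j\le\frac{r_{j-1}}Q,\qquad V_{j-1}\bar\tau_j=Q^{d-1}K\,\frac{V_{j-1}}{U_j}\,r_{j-1}\le\frac{r_{j-1}}{Q^{d+1}}.
\end{equation}
For $j\ge3$ this gives $\bar\tau_j\le\ell_{j-2}/V_{j-1}\le\tau_{j-1}$. Both ends are powers of $L+1$, so $\tau_{j-1}$ is an integer multiple of $\bar\tau_j$.

By \eqref{Efficiency}, $c_j$ is comparable to $b(N_j)$, with constants depending on $L$ and $K$. We take $K$ so large that $c_j\le1$ for all $j$. Then $S_j$ is positive and decreasing. Its limit is zero, because $\sum c_j^2S_j^2\le S_1$ and $\sum c_j^2=\infty$. We fix $J\ge2$ with $S_{J+1}\le L^{-2}$.

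In both cases $\sum_{j\le J}a_j^2\le1/L$.

\emph{Step 2: the jets.} Let $X_1(t)=V_1te_1$. For $j\ge2$, let $(y_{j,l})_{l\in\Z}$ run through the grid $Q^{-1}r_{j-1}\{0,\dots,Q-1\}^{d-1}$ periodically, with period $Q^{d-1}$. Define
\[
Y_j(t)=\bigl(U_j(t-l\tau_j),\,y_{j,l}\bigr)\quad\text{for }l\tau_j\le t<(l+1)\tau_j,\qquad X_j=X_{j-1}+Y_j.
\]
Thus a box of level $j$ crosses its parent in time $\tau_j$, and then jumps to the start of another line of the grid. The path $X_j$ can jump only at times in $\tau_j\Z$, and has velocity $V_je_1$ at all other times.

We use $L$ translates of this motion:
\[
\Phi_j(t,x)=\sum_{\alpha=0}^{L-1}\phi_j\Bigl(x-\frac{2\pi\alpha}Le_2-X_j\Bigl(t-\frac{\alpha\tau_2}L\Bigr)\Bigr).
\]
In the first case only $\alpha=0$ occurs, and there is no shift. The second coordinate of $X_j+\Omega_j$ stays in $[0,2r_1]$, so the $L$ terms have disjoint supports. Since $\tau_2/\tau_j\equiv1$ modulo $L$, the term of index $\alpha$ jumps only at times in $\tau_j(\Z+\alpha/L)$. So, for $j\ge2$, the jumps of $\Phi_j$ lie in $(\tau_j/L)\Z$, and \emph{only one box jumps at a time}.

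Now set
\[
f_j=\frac{S_j}{V_j}\Phi_j,\qquad f=\sum_{j=1}^Jf_j,\qquad\rho=\sum_{j=1}^Jf_j^2+S_{J+1}\Phi_J.
\]
We have $f_j^2=a_j^2\Phi_j=(S_j-S_{j+1})\Phi_j$, and therefore
\begin{equation}\label{Telescope}
\rho=S_1\Phi_1+\sum_{j=2}^JS_j(\Phi_j-\Phi_{j-1}).
\end{equation}
In particular $\int\rho\,dx=LS_1=1$.

Next, $\|f_j\|_\infty=a_j|\Omega_j|^{-1/2}$ and $\|f_j\|_1=La_j|\Omega_j|^{1/2}$. Hence $\|f_if_j\|_1\le La_ia_jB^{i-j}$ for $i<j$. In the first case $\rho=f^2$, and in the second case
\begin{equation}\label{Est1}
\|\rho-f^2\|_1\le LS_{J+1}+2\sum_{i<j}\|f_if_j\|_1\le\frac1L+\frac CB.
\end{equation}
Finally, $|\hat f(k)|\le L\sum_ja_j\pp_j(k)^{1/2}$, and $|k_1|/|k|\le\varepsilon_j(k)$ for each $j$. By Lemma~\ref{Box} and \eqref{Orth},
\begin{equation}\label{Est2}
\|f\|_1\le C\Bigl(\frac LK\Bigr)^{1/2},\qquad\sum_{k\ne0}\frac{k_1^2}{|k|^2}|\hat f(k)|^2\le CLK^{-1/8}.
\end{equation}

\emph{Step 3: the error at a fixed frequency.} Fix $k\ne0$ and write $n=n(k)$. For a bounded function $u$ of time, let
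\[
\Du[u](t)=\int_{-\infty}^te^{-n(t-s)}u(s)\,ds.
\]
Then $|\Du[u]|\le\sup|u|/n$. If $u$ is right-continuous and piecewise smooth, then $\Du[u']=u-n\Du[u]$, where $u'$ includes the jumps at times up to $t$.

By \eqref{Telescope}, $\hat g_n-\hat f=\sum_jS_jz_j$, where $\Phi_0=0$ and
\[
z_j=-ik_1\Du[\hat\Phi_j-\hat\Phi_{j-1}]-\hat\Phi_j/V_j.
\]
At $k=0$ the same identity holds with $z_j=-L/V_j$. We claim that, for all $t$ and $k$,
\begin{equation}\label{Pointwise}
|z_1|\le L\varepsilon_1\frac{|\hat\phi_1|}{V_1},\qquad|z_j|\le(L\varepsilon_j+2)\frac{|\hat\phi_j|}{V_j}+CLE_j\quad(j\ge2).
\end{equation}
Here $E_j(0)=0$ and, with $\underline n_{j-1}$ as in \eqref{LowerBound},
\[
E_j(k)=\frac1{\underline n_{j-1}(k)}\times
\begin{cases}
\ell_{j-1}^{-1},&|k|>Q^{1/2}N_{j-1},\\
Q^{-1}r_{j-1}|k|^2,&0<|k|\le Q^{1/2}N_{j-1}.
\end{cases}
\]
The claim is clear at $k=0$, where $\varepsilon_j=1$.

\emph{High frequencies, and the first level.} Between jumps, $\partial_t\hat\Phi_j=-ik_1V_j\hat\Phi_j$. Applying $\Du$, we find
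\[
(n-ik_1V_j)\,\Du[\hat\Phi_j]=\hat\Phi_j-\mathcal J_j,
\]
where $\mathcal J_j(t)$ is the sum of the jumps of $\hat\Phi_j$ at times $s\le t$, each multiplied by $e^{-n(t-s)}$. We have $\mathcal J_1=0$. For $j\ge2$, each jump has modulus at most $2|\hat\phi_j|$, so
\[
|\mathcal J_j|\le\frac{2|\hat\phi_j|}{1-e^{-n\tau_j/L}}\le2|\hat\phi_j|+\frac{2L}{n\tau_j}.
\]
Also
\[
-ik_1\Du[\hat\Phi_j]-\frac{\hat\Phi_j}{V_j}=\frac1{V_j}\cdot\frac{-n\hat\Phi_j+ik_1V_j\mathcal J_j}{n-ik_1V_j}.
\]
If \eqref{GoodSet} holds at level $j$, then $|k|\le N_j$ and $|k_1|\ge N_j/K^3$. In that case $n\le\mu(N_j)\le|k_1|V_j/K$. So $n/|n-ik_1V_j|\le\varepsilon_j(k)$ for every $k\ne0$. This proves the bound on $z_1$, using only $0<n\le\mu(|k|)$.

For $j\ge2$ we have $V_j\tau_j\ge\ell_{j-1}$, and Lemma~\ref{Box} gives $|k_1\Du[\hat\Phi_{j-1}]|\le2L/(n\ell_{j-1})$. Altogether,
\[
|z_j|\le(L\varepsilon_j+2)\frac{|\hat\phi_j|}{V_j}+\frac{4L}{n\ell_{j-1}}.
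\]
By \eqref{LowerBound}, this is \eqref{Pointwise} for $|k|>Q^{1/2}N_{j-1}$.

\emph{Low frequencies.} Let $j\ge2$ and $0<|k|\le Q^{1/2}N_{j-1}$. Then $\ell_j|k_1|\le K^2Q^{1/2}/B<1/K$, so $\varepsilon_j(k)=1$. The term $\hat\Phi_j/V_j$ is thus bounded by the first term in \eqref{Pointwise}.

The difference $\hat\Phi_j-\hat\Phi_{j-1}$ is a sum of $L$ time translates of $u_1u_2$, each multiplied by a phase, where
\[
u_1(t)=e^{-ik\cdot X_{j-1}(t)},\qquad u_2(t)=\hat\phi_j(k)e^{-ik\cdot Y_j(t)}-\hat\phi_{j-1}(k).
\]
The function $u_2$ has period $\bar\tau_j$, and $|u_2|\le2$. Over one period, $Y_j$ is uniformly distributed on the product of $[0,\ell_{j-1})$ with the grid. Convolving this distribution with the uniform one on $\{0\}\times[0,r_{j-1}/Q)^{d-1}$ gives the uniform distribution on $\Omega_{j-1}$. Also $|\hat\phi_j(k)-1|\le C|k|\ell_j$. By \eqref{Separation}, the time average $\bar u_2$ therefore satisfies
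\[
|\bar u_2|\le C|k|\,r_{j-1}/Q.
\]

Let $u_3(t)=\int_0^t(u_2-\bar u_2)\,ds$. Then $|u_3|\le4\bar\tau_j$, and $u_3$ vanishes on $\bar\tau_j\Z$, which contains all jump times of $u_1$. So $u_1u_3$ is Lipschitz, and
\[
u_1u_2=\bar u_2u_1+(u_1u_3)'+ik_1V_{j-1}u_1u_3.
\]
Applying $\Du$ and using \eqref{Separation} and \eqref{LowerBound},
\[
|\Du[u_1u_2]|\le8\bar\tau_j+\frac{|\bar u_2|+4|k|V_{j-1}\bar\tau_j}n\le8\bar\tau_j+\frac{C|k|\,r_{j-1}}{Q\,\underline n_{j-1}(k)}.
\]
In the present range of $k$,
\[
\underline n_{j-1}(k)\le Q^{d/4}\,|k|\,\frac{\mu(N_{j-1})}{N_{j-1}}\le Q^dV_{j-1}|k|.
\]
Together with \eqref{Separation}, this gives $\bar\tau_j\le|k|r_{j-1}/(Q\,\underline n_{j-1}(k))$. Hence $|k_1\Du[u_1u_2]|\le CE_j(k)$, and \eqref{Pointwise} is proved.

\emph{Step 4: summation.} Write $s=|k|/N_{j-1}$, so that $\omega_{j-1}(k)\le K^{1/4}\omega(s)$ for $k\ne0$. At most $C(2^iN_{j-1})^d$ frequencies have $2^{i-1}<s\le2^i$, for any $i\in\Z$. Since $2\gamma=d+2$, we get
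\begin{align*}
\sum_k\omega_{j-1}E_j^2&\le CK^3b(N_{j-1})^2\Bigl(\sum_{2^i>Q^{1/2}}2^{-2i+\frac34i}+Q^{-2}\sum_{2^i\le2Q^{1/2}}2^{2i+\frac34|i|}\Bigr)\\
&\le CK^3Q^{-1/2}\,b(N_{j-1})^2.
\end{align*}
Recall that $S_jb(N_{j-1})\le C_{L,K}\,a_{j-1}$ and $S_j|\hat\phi_j|/V_j=a_j\pp_j^{1/2}$. We apply \eqref{Orth} to each kind of term in \eqref{Pointwise}, using the weights $\omega_{j-1}$ for the terms $E_j$. By Lemma~\ref{Box} and $\sum a_j^2\le1/L$,
\begin{equation}\label{Est3}
\|g_n(t)-f(t)\|_2^2\le CLK^{-1/8}+\frac CL+C_{L,K}\,Q^{-1/2}.
\end{equation}
In the first case only the first term is present.

We now choose $L$, then $K$, then $Q$ large enough; in the first case we choose only $K$. Then \eqref{Est1}, \eqref{Est2} and \eqref{Est3} give \eqref{B1}, \eqref{B2} and \eqref{B3}.

Our bounds on $\hat f$ and on the $z_j$ are square summable and independent of time. Each $\hat g_n(\cdot,k)$ is continuous, so $g_n\in C(\R,L^2)$ by dominated convergence.
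\end{proof}

\subsection{The perturbation}\label{ss:pert}
From now on $m$ satisfies the hypotheses of Lemma~\ref{IterLemma}. A \emph{rational direction} is a vector $\xi=\zeta/|\zeta|$ with $\zeta\in\Z^d\setminus\{0\}$. The following proposition cancels one layer of stress.

\begin{prop}\label{Layer}
Let $\xi$ be a rational direction, $h,\epsilon>0$, $I'$ a bounded open interval, and $\chi\in C_c(I'\times\T^d)$ with $0\le\chi\le1$. There are $w\in C_c(I',H)$ and a symmetric $F\in C_c(I',L^1)$ with zero spatial mean such that
\begin{equation}\label{LinearEq}
\partial_tw+Dw+P_H\Div F=0
\end{equation}
and, at every time,
\begin{equation}\label{LayerEst}
\|w\|_1\le\epsilon,\qquad\|w\otimes w-F-h\chi\,\xi\otimes\xi\|_1\le h\int\chi(1-\chi)\,dx+\epsilon.
\end{equation}
\end{prop}

We define $w$ and $F$ here, and prove \eqref{LayerEst} in the next subsection.

By mollifying in time and taking Fej\'er means in space, we may assume that
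\[
\chi(t,x)=\sum_{|p|\le p_0}\chi_p(t)e^{ip\cdot x},\qquad\chi_p\in C_c^\infty(I'),\quad p_0\ge1.
\]
Let $A$ be an integer matrix with non-zero orthogonal rows, the first of which is $\zeta$. Then $A\xi=|\zeta|e_1$ and $|k|\le|A^Tk|\le C_A|k|$.

Take an integer $\sigma>2p_0$ and put $\lambda=\sigma|\zeta|\sqrt h$. For a function $u$ on $\R\times\T^d$ write
\[
u^\sigma(t,x)=u(\lambda t,\sigma Ax).
\]
This change of variables preserves spatial integrals, sends the frequency $k$ to $\sigma A^Tk$, and satisfies $\xi\cdot\nabla u^\sigma=\sigma|\zeta|(\partial_1u)^\sigma$. For $k\ne0$ and $|p|\le p_0$,
\begin{equation}\label{Freq}
\tfrac12\sigma|k|\le|\sigma A^Tk+p|\le2C_A\sigma|k|.
\end{equation}

Let $\mu$ be as in Lemma~\ref{Majorant}, and define
\[
n_p(k)=\lambda^{-1}\bigl(1+m(\sigma A^Tk+p)\bigr),\qquad\tilde\mu(r)=\lambda^{-1}\mu(2C_A\sigma r).
\]
Then $\tilde\mu$ is admissible. By \eqref{Freq}, all the $n_p$ belong to $\mathcal N(\tilde\mu,\kappa)$, with $\kappa=(4C_0C_A)^{-1}$. Let $f,\rho$ be given by Proposition~\ref{Block} for $\tilde\mu$, $\kappa$ and a small $\eta$, and write $g_p=g_{n_p}$. Set
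\[
G=\sqrt h\sum_p\chi_p\,e^{ip\cdot x}g_p^\sigma,\qquad\tilde G=\sqrt h\sum_p\chi_p'\,e^{ip\cdot x}g_p^\sigma.
\]
These functions are real, because $m$ is even and so $g_{-p}=\overline{g_p}$.

The definitions of $n_p$ and $\lambda$ give
\[
(\partial_t+D+1)\bigl(\sqrt h\,e^{ip\cdot x}g_p^\sigma\bigr)=-h\,e^{ip\cdot x}\,\xi\cdot\nabla\rho^\sigma.
\]
Summing against $\chi_p$, we obtain
\begin{equation}\label{ScalarEq}
(\partial_t+D)G+\xi\cdot\nabla\bigl(h\chi(\rho^\sigma-1)\bigr)=Z,\qquad Z=\tilde G-G+h(\xi\cdot\nabla\chi)(\rho^\sigma-1).
\end{equation}
By \eqref{Freq}, the spectra of $G$, $Z$ and $\chi(\rho^\sigma-1)$ lie in $|k|\ge\sigma/2$. We define
\[
w=P_H(G\xi),\qquad F=h\chi(\rho^\sigma-1)\,\xi\otimes\xi-\AD(Z\xi).
\]
Then \eqref{LinearEq} holds, $w\in C_c(I',H)$, and $F$ has zero mean. At this stage $F$ is only bounded in time with values in $L^1$.

We split $w=w^{(p)}+w^{(c)}+w^{(d)}$ into a principal part, an incompressibility corrector and a dissipative corrector:
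\[
w^{(p)}=\sqrt h\,\chi f^\sigma\xi,\qquad w^{(c)}=P_Hw^{(p)}-w^{(p)},\qquad w^{(d)}=P_H\bigl(G\xi-w^{(p)}\bigr).
\]

\subsection{Estimating the stress}\label{ss:stress}
Until the end of the proof of Proposition~\ref{Layer}, $C$ may depend on $d,\zeta,h,\chi$, but not on $\sigma$, $\eta$ or the block. By \eqref{B1} and \eqref{B3}, $\|f\|_2\le2$ and $\|g_p\|_2\le3$. We write
\begin{align*}
w\otimes w-F-h\chi\,\xi\otimes\xi&=\underbrace{w\otimes w-w^{(p)}\otimes w^{(p)}}_{\text{corrector error}}+\underbrace{\AD(Z\xi)}_{\text{linear error}}\\
&\quad+\underbrace{h\bigl(\chi^2(f^\sigma)^2-\chi\rho^\sigma\bigr)\xi\otimes\xi}_{\text{oscillation error}}.
\end{align*}

\subsubsection{Corrector error}
By \eqref{B3},
\[
\|w^{(d)}\|_2\le\sqrt h\sum_p|\chi_p|\,\|g_p-f\|_2\le C\eta.
\]
To bound $w^{(c)}$, consider $e^{ip\cdot x}f^\sigma\xi$ for a fixed $p$. The mode $k=0$ of $f$ contributes at most $\|f\|_1\le\eta$. A mode $k\ne0$ becomes $k'=\sigma A^Tk+p$, and by \eqref{Freq} the component of $\xi$ along $k'$ has length
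\[
\frac{|k'\cdot\xi|}{|k'|}\le2|\zeta|\,\frac{|k_1|}{|k|}+\frac{2p_0}\sigma.
\]
Now \eqref{B2} gives $\|w^{(c)}\|_2\le C(\eta+\sigma^{-1})$. Since $\|w^{(p)}\|_2\le C$ and $\|w^{(p)}\|_1\le C\eta$, we conclude that
\[
\|w\|_1+\|w\otimes w-w^{(p)}\otimes w^{(p)}\|_1\le C(\eta+\sigma^{-1}).
\]

\subsubsection{Linear error}
We have $\|Z\|_1\le C$, because $\|g_p\|_2\le3$ and $\|\rho\|_1=1$. Lemma~\ref{AntiDiv} gives $\|\AD(Z\xi)\|_1\le C\sigma^{-1}$.

\subsubsection{Oscillation error}
Pointwise,
\[
|\chi^2(f^\sigma)^2-\chi\rho^\sigma|\le|(f^2-\rho)^\sigma|+\chi(1-\chi)\rho^\sigma.
\]
The spectrum of $\chi(1-\chi)$ lies in $|k|\le2p_0<\sigma$, and that of $\rho^\sigma-1$ lies in $|k|\ge\sigma$. So the last term has the same integral as $\chi(1-\chi)$. By \eqref{B1}, the oscillation error has $L^1$ norm at most $h\eta+h\int\chi(1-\chi)\,dx$.

\medskip
For $\sigma$ large and $\eta$ small, these three estimates give \eqref{LayerEst} with $\epsilon/2$ in place of $\epsilon$. Finally we mollify $w$ and $F$ in time. This preserves \eqref{LinearEq} and makes $F$ continuous. Since $w$ is uniformly continuous in $L^2$ and $\chi$ is uniformly continuous, \eqref{LayerEst} holds if the mollification scale is small enough. Proposition~\ref{Layer} is proved.

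\subsubsection{Conclusion of the proof}
Let $(v_q,R_q)$ and $\delta$ be as in Lemma~\ref{IterLemma}, and put $\delta'=\delta/(8d)$.

We first decompose the stress into layers. We claim that there are numbers $h_l>0$, rational directions $\xi_l$, a locally finite family of bounded open intervals $I_l$ with closure in $I$, and functions $\chi_l\in C_c(I_l\times\T^d)$ with values in $[0,1]$, indexed by $l\ge1$, such that at every time
\begin{equation}\label{Layers}
\Bigl\|R_q-\sum_lh_l\chi_l\,\xi_l\otimes\xi_l\Bigr\|_1+\sum_lh_l\int\chi_l(1-\chi_l)\,dx\le\delta'.
\end{equation}

By a locally finite partition of unity in time, it suffices to treat a stress with compact time support, using finitely many terms and an arbitrary constant tolerance. Such a stress is a limit in $C_tL^1_x$ of finite sums $\sum_i\psi_i(t)R_i(x)$, with continuous $\psi_i\ge0$ and simple functions $R_i\ge0$. By the spectral theorem and the density of rational directions, it is also a limit of finite sums of terms $a\,\xi\otimes\xi$, with $a\ge0$ continuous and compactly supported. For one such term and a small $h$, take
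\[
\chi_l=\min\bigl(1,(a/h-l+1)_+\bigr),\qquad l\ge1.
\]
Only finitely many of these are non-zero, $\sum_lh\chi_l=a$, and $\sum_lh\chi_l(1-\chi_l)\le h$. This proves \eqref{Layers}.

We apply Proposition~\ref{Layer} to the layers one after another, with tolerances $\epsilon_l\le\min(1,2^{-l}\inf_{I_l}\delta')$, and obtain pairs $(w_l,F_l)$. Taking the trace in \eqref{LayerEst} shows that $\|w_l\|_2^2\le C(d)(h_l+1)$, whatever $\epsilon_l$ is.

Let $u_l=v_q+\sum_{i<l}w_i$ and $U_l=|u_l|+|v_q|$. For every $\Lambda>0$,
\[
\|U_lw_l\|_1\le\Lambda\|w_l\|_1+\|(U_l-\Lambda)_+\|_2\,\|w_l\|_2.
\]
Since $U_l$ is continuous in $L^2$ on the closure of $I_l$, the norm $\|(U_l-\Lambda)_+\|_2$ tends to zero uniformly there as $\Lambda\to\infty$. So we can also choose $\epsilon_l$ small enough that $\|U_lw_l\|_1\le2^{-l}\delta'$ at every time.

Define, with locally finite sums,
\[
v_{q+1}=v_q+\sum_lw_l,\qquad\tilde R=v_q\otimes v_q+R_q+\sum_lF_l-v_{q+1}\otimes v_{q+1}.
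\]
By \eqref{LinearEq}, the pair $(v_{q+1},\tilde R)$ satisfies the equation in \eqref{ApproxEq}. Expanding,
\begin{align*}
\tilde R&=\Bigl(R_q-\sum_lh_l\chi_l\,\xi_l\otimes\xi_l\Bigr)-\sum_l\bigl(w_l\otimes w_l-F_l-h_l\chi_l\,\xi_l\otimes\xi_l\bigr)\\
&\quad-\sum_l(u_l\otimes w_l+w_l\otimes u_l).
\end{align*}
Hence $\|\tilde R\|_1\le4\delta'$ and $\|v_{q+1}-v_q\|_1\le\delta'$. Because each $F_l$ has zero mean, $\En(v_{q+1},\tilde R)=\En(v_q,R_q)$. It follows that
\begin{align*}
\|v_{q+1}-v_q\|_2^2&=\int\Tr(R_q-\tilde R)\,dx-2\sum_l\int v_q\cdot w_l\,dx\\
&\le\int\Tr R_q\,dx+(4\sqrt d+2)\delta'.
\end{align*}
We set $R_{q+1}=\tilde R+|\tilde R|\Id\ge0$. Then $\int\Tr R_{q+1}\,dx\le2d\|\tilde R\|_1\le\delta$, and the energy changes by $d\|\tilde R\|_1\le\delta$. All four estimates of Lemma~\ref{IterLemma} hold.\qed

\section{Proof of Theorem~\ref{ApproxThm}}\label{s:approx}

Write $\mathcal A=|\nabla|^{3/2}T_M$.

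\subsection{Necessity}
Let $\beta\le0$. The inverse of $T_M$ is bounded on $L^1$: it is the identity if $\beta=0$, and Lemma~\ref{LogKernel} applies to it if $\beta<0$. By Lemma~\ref{Mazya}, $\|v-u\|_2\le C\|\mathcal A(v-u)\|_1$.

If (1) held, $u$ would be a limit of weak solutions in $C_tL^2_x$, and hence a weak solution itself. A smooth solution has non-increasing energy, so one with compact support in time is zero. This contradicts $u\ne0$.

\subsection{Sufficiency}
Let $\beta>0$. It is enough to prove Proposition~\ref{Layer} with the additional bound $\sup_t\|\mathcal Aw\|_1\le\epsilon$. Indeed, Lemma~\ref{IterLemma} and Proposition~\ref{hPrinciple} control the $L^1$ distance by adding up the bounds for the layers, and the same sums then control $\|\mathcal A(v-u)\|_1$. The proof of Theorem~\ref{MainThm}(2b) applies to the given $u$ directly, since $Du$ is smooth.

We use a single smoothed jet, and put the dissipation into the stress. For $N\ge K^3$ let $\Omega$ be the box of Lemma~\ref{Box} with $r=K/N$, and let $V=|\Omega|^{-1/2}$. Take a smooth probability density $\varphi_N$, rescaled so as to be supported in the ball of radius $1/N$. Define
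\[
f(t,x)=V\,(\mathbf 1_\Omega*\varphi_N)(x-Vte_1),\qquad\rho=Vf.
\]
Then $\partial_tf=-\partial_1\rho$ and $\int\rho\,dx=1$. The function $\rho-f^2=f(V-f)$ is at most $V^2$, and is supported within distance $1/N$ of the boundary of the moving box. So $\|\rho-f^2\|_1\le C/K$. The bounds \eqref{Est2} hold with $L=1$, by the same proof. Thus, given $\eta$, we can fix $K$ so that \eqref{B1} and \eqref{B2} hold for all $N\ge K^3$. Moreover
\[
\|f\|_1+N^{-2}\|\nabla^2f\|_1\le C_KN^{-3/2}.
\]

We repeat Subsection~\ref{ss:pert} with $g_p=f-\int f\,dx$ for every $p$. Note that $\|g_p-f\|_2\le\eta$. In place of \eqref{ScalarEq} we now have
\[
\partial_tG+\xi\cdot\nabla\bigl(h\chi(\rho^\sigma-1)\bigr)=Z+G.
\]
So \eqref{LinearEq} holds with $w=P_H(G\xi)$ and
\[
F=h\chi(\rho^\sigma-1)\,\xi\otimes\xi-\AD\bigl((Z+G)\xi\bigr)-\AD Dw.
\]
The estimates of Subsection~\ref{ss:stress} apply, uniformly in $N$, to every term except $\AD Dw$. We fix $\sigma$ and $\eta$ as before, and let $N\to\infty$.

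With constants independent of $N$, we have $\|G\|_1\le CN^{-3/2}$ and $\|\nabla^2G\|_1\le CN^{1/2}$. Both $\AD Dw$ and $\mathcal Aw$ are obtained from $T_MG=\mathcal K*G$ by a smooth homogeneous multiplier of degree $\frac32$. By \eqref{LP},
\begin{align*}
\|\AD Dw\|_1+\|\mathcal Aw\|_1&\le C\sum_{i\ge0}2^{3i/2}\|\Delta_i\mathcal K\|_1\min\bigl(\|G\|_1,\,2^{-2i}\|\nabla^2G\|_1\bigr)\\
&\le C\sum_{i\ge0}\|\Delta_i\mathcal K\|_1\min\bigl((2^i/N)^{3/2},\,(N/2^i)^{1/2}\bigr).
\end{align*}
By Lemma~\ref{LogKernel}, the last sum tends to zero as $N\to\infty$. This gives \eqref{LayerEst} and the additional bound, and completes the proof.\qed

\end{document}
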